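\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title{Exterior powers of bifurcation currents for Kleinian groups and linear representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\PSL}{\mathrm{PSL}(2,\mathbb C)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Bif}{\mathrm{Bif}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\supp}{Supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
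\newtheorem{theo}{Theorem}

\begin{document}

\begin{abstract}
A holomorphic family of representations of a group $G$ into $\PSL$, together with a random walk on $G$, determines a bifurcation current. Deroin and Dujardin proved that its support is the bifurcation locus when the walk has an exponential moment, and conjectured that its exterior powers have the same support. We prove this conjecture. We only need a finite first moment, and each factor of the exterior product may come from a different random walk. The result extends to generically Zariski dense families in any complex simple algebraic group.
\end{abstract}

\maketitle

\section{Introduction}

In many holomorphic families of dynamical systems, a Lyapunov exponent $\chi$ is a plurisubharmonic (psh) function of the parameter, and the current $dd^c\chi$ records where the dynamics bifurcates. For rational maps of $\pp^1$, DeMarco \cite{demarco} showed that the support of this current is the bifurcation locus. Its exterior powers, studied since \cite{bb, df}, detect several independent bifurcations taking place together, and their supports are in general strictly smaller. We show that groups behave in the opposite way: near any bifurcation, there are as many independent ones as the dimension of the family allows.

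\medskip

Let $G$ be a finitely generated group, $\La$ a connected complex manifold, and $(\rho_\la)_{\la\in\La}$ a holomorphic family of representations of $G$ into $\PSL$. We write $g_\la=\rho_\la(g)$. A parameter is \emph{stable} if its representation is quasi-conformally conjugate to those of all nearby parameters. The remaining parameters form the \emph{bifurcation locus} $\Bif$. Call a probability measure $\mu$ on $G$ \emph{admissible} if its support generates $G$ as a semigroup and
\begin{equation}\label{eq:M}
\la\longmapsto\int_G\log\norm{g_\la}\,d\mu(g)\quad\text{is locally bounded on }\La. \tag{M}
\end{equation}
Condition \eqref{eq:M} holds as soon as the word length is $\mu$-integrable. Denoting by $\mu^n$ the convolution powers of $\mu$, the Lyapunov exponent and the \emph{bifurcation current} are
\[
\chi_\mu(\la)=\lim_{n\to\infty}\frac1n\int_G\log\norm{g_\la}\,d\mu^n(g),\qquad T_\mu=dd^c\chi_\mu .
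\]
The exponent is infinite wherever the integral in \eqref{eq:M} is, so a first moment is needed to define $T_\mu$ at all.

This current was introduced by Deroin and Dujardin \cite{dd}. Their main theorem states that $\supp(T_\mu)=\Bif$ for non-trivial, generically faithful and generically non-elementary families, provided $\mu$ has an exponential moment. In \cite[\S5.2.2]{dd} they conjecture that if distinct parameters give non-conjugate representations, then $\supp(T_\mu^k)=\Bif$ for every $k\leq\dim\La$. To our knowledge this has remained open for all $k\geq2$.

Define the \emph{rank} of the family as the maximum over $\la$ of the dimension of the space spanned by the differentials of the functions $\la\mapsto\tr^2(g_\la)$, $g\in G$. These functions determine a non-elementary representation up to conjugacy. Hence the rank is the dimension of the image of $\La$ in the character variety, and it equals $\dim\La$ in the situation of the conjecture.

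\begin{theo}\label{theo:kleinian}
Let $(\rho_\la)$ be a holomorphic family of representations of $G$ into $\PSL$, of rank $r\geq1$, containing a non-elementary representation. Let $\mu_1,\ldots,\mu_k$ be admissible measures. Then
\[
\supp\left(T_{\mu_1}\wedge\cdots\wedge T_{\mu_k}\right)=\Bif\qquad\text{if }1\leq k\leq r,
\]
and $T_{\mu_1}\wedge\cdots\wedge T_{\mu_k}=0$ if $k>r$.
\end{theo}

This proves the conjecture. For $k=1$ it removes the exponential moment from the theorem of \cite{dd}. For $k=r=\dim\La$ it says that $\chi_\mu$ solves the homogeneous complex Monge--Amp\`ere equation on an open set only if the family is stable there.

\medskip

The same holds in higher dimension. Let $V$ be a Hermitian vector space with $2\leq\dim V<\infty$. An element of $\SL(V)$ is \emph{proximal} if it has a unique eigenvalue of maximal modulus, counted with multiplicity. Following Martin-Baillon \cite{mb}, a family of representations into $\SL(V)$ is \emph{proximally stable} on a connected open set if each $g\in G$ is proximal either at all of its points or at none. In this context $\Bif$ is the set of parameters having no such neighborhood. The definitions of $\chi_\mu$ and $T_\mu$ are unchanged.

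Martin-Baillon proved that if all the $\rho_\la$ are strongly irreducible and proximal, and $\mu$ has an exponential moment, then proximal stability is equivalent to the pluriharmonicity of both the largest and the smallest Lyapunov exponents. We show in Proposition \ref{prop:k1} that the largest exponent suffices, under \eqref{eq:M} alone.

For exterior powers, we consider families with values in an algebraic group $H\subset\SL(V)$. Their rank is defined as above, using the functions $t_g(\la)=\tr\Ad(g_\la)$, where $\Ad$ is the adjoint representation of $H$.

\begin{theo}\label{theo:simple}
Let $H\subset\SL(V)$ be a connected complex algebraic group with simple Lie algebra, acting irreducibly on $V$. Let $(\rho_\la)$ be a holomorphic family of representations of $G$ into $H$, of rank $r\geq1$, containing a Zariski dense representation. Let $\mu_1,\ldots,\mu_k$ be admissible measures. Then $T_{\mu_1}\wedge\cdots\wedge T_{\mu_k}$ has support $\Bif$ if $1\leq k\leq r$, and vanishes if $k>r$.
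\end{theo}

Simplicity cannot be replaced by semisimplicity (see \S\ref{subs:semisimple}).

Both theorems rest on the following statement, which requires no assumption on the Zariski closure beyond the usual ones. Let $\ell_g(\la)$ be the logarithm of the spectral radius of $g_\la$.

\begin{theo}\label{theo:current}
Let $(\rho_\la)$ be a holomorphic family of strongly irreducible and proximal representations of $G$ into $\SL(V)$, and let $\mu$ be admissible. For every positive closed current $S$ of bidegree $(p,p)$ on $\La$, with $0\leq p<\dim\La$,
\[
\supp(T_\mu\wedge S)=\overline{\bigcup_{g\in G}\supp(dd^c\ell_g\wedge S)}.
\]
\end{theo}

The arguments of \cite{dd, mb} use Le Page's spectral gap theorem to bound the area of certain graphs, and then construct a holomorphic family of boundary maps. Our proof of Theorem \ref{theo:current} uses neither. A cut-off of $S$ yields a signed measure on $\La$ whose integral against every continuous psh function is non-negative. Integrating the norm cocycle against this measure gives a real cocycle over the shift, whose backward sums are bounded below. Where $T_\mu\wedge S$ vanishes this cocycle has mean zero, so it is a coboundary, and this constrains every element of $G$.

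We then argue by induction on $k$, restricting the family to a hypersurface. This strategy is familiar for rational maps \cite{dujardin}, and it also underlies the evidence given for the conjecture in \cite{dd}. The difficulty is to find a hypersurface along which the family still bifurcates. We use hypersurfaces on which an attracting point persistently lies in a repelling hyperplane.

\medskip

Section \ref{sec:prelim} collects the known results that we use. Theorem \ref{theo:current} is proved in Section \ref{sec:current}, and Theorems \ref{theo:simple} and \ref{theo:kleinian} in Section \ref{sec:powers}. Section \ref{sec:further} contains some comments.

\section{Preliminaries}\label{sec:prelim}

\subsection{Potentials}
Until \S\ref{subs:mobius}, representations take their values in $\SL(V)$, and $m=\dim\La$. We drop $\mu$ from the notation when only one measure is involved. The norm on matrices is the operator norm. For $x\in\pp(V)$, we denote by $\norm{\gamma x}$ the norm of the image under $\gamma$ of a unit vector of $x$.

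For a compact set $K\subset\La$ put
\[
L_K(g)=\max_{\la\in K}\ \log\max\left(\norm{g_\la},\Vert g_\la^{-1}\Vert\right).
\]
This is a non-negative subadditive function on $G$. The function $\la\mapsto\log\norm{g_\la}$ is continuous, non-negative and psh, and $\norm{\gamma^{-1}}\leq\norm{\gamma}^{\dim V-1}$ on $\SL(V)$. So \eqref{eq:M} and the submean inequality give $\int L_K\,d\mu<\infty$.

Along $n=2^j$, the limits defining $\chi$ and $\ell_g=\lim\frac1n\log\norm{g_\la^n}$ are decreasing. Hence these functions are psh, non-negative and locally bounded. Moreover $\ell_g$ is continuous. We write $\chi^\wedge$ and $\ell_g^\wedge$ for the corresponding functions of the family $\wedge^2\rho_\la$. Thus $\chi^\wedge\leq2\chi$ and $\ell_g^\wedge\leq2\ell_g$, and the second inequality is strict exactly where $g_\la$ is proximal.

Exterior products are understood in the sense of Bedford and Taylor: $dd^cu\wedge S=dd^c(uS)$ for a locally bounded psh function $u$ and a positive closed current $S$. A product $dd^cu_1\wedge\cdots\wedge dd^cu_k$ of this kind is symmetric in the $u_i$ and gives no mass to proper analytic subsets. If $u$ is continuous, $dd^cu\wedge S$ depends continuously on $S$ in the weak topology. See \cite[Chapter III]{demailly}.

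\subsection{Products of random matrices}
A representation is \emph{strongly irreducible} if it preserves no finite union of proper non-zero subspaces, and \emph{proximal} if its image contains a proximal element. We call it \emph{SIP} if it has both properties. An irreducible representation is proximal as soon as the matrices $\rho(g)/\norm{\rho(g)}$ accumulate on a matrix of rank one \cite[Lemma 4.1]{bq}.

The following results are due to Furstenberg, and to Guivarc'h and Raugi. They can be found in \cite[Chapters 4 and 10]{bq}.

\begin{thm}\label{thm:furstenberg}
Let $\mu$ be admissible and let $\rho_\la$ be SIP. Then:
\begin{enumerate}[i.]
\item $\chi^\wedge(\la)<2\chi(\la)$;
\item $\frac1n\int\log\norm{g_\la x}d\mu^n(g)\to\chi(\la)$, uniformly in $x\in\pp(V)$;
\item there is a unique stationary probability measure $\nu_\la$ on $\pp(V)$; it gives no mass to hyperplanes, and $\chi(\la)=\iint\log\norm{g_\la x}\,d\mu(g)\,d\nu_\la(x)$;
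\item for $\mu^\nn$-a.e. sequence $(g_0,g_1,\ldots)$ there is a line $\xi_\la\in\pp(V)$ which is the range of every cluster value of $(g_0\cdots g_n)_\la/\norm{(g_0\cdots g_n)_\la}$; the law of $\xi_\la$ is $\nu_\la$.
\end{enumerate}
\end{thm}

It follows that \emph{$\chi$ is continuous at every SIP parameter}. Indeed, by the Markov property, $\chi$ is bounded below by each of the continuous functions $\la\mapsto\frac1n\min_x\int\log\norm{g_\la x}d\mu^n(g)$. So {\it ii.} gives lower semicontinuity at such a parameter.

We also need the weak law of large numbers for the spectral radius, which holds without irreducibility.

\begin{thm}[Aoun--Sert \cite{as}]\label{thm:as}
If $\mu$ is admissible, then for every $\la$ the random variables $\frac1n\ell_{g_n\cdots g_1}(\la)$ converge to $\chi(\la)$ in $L^1(\mu^\nn)$.
\end{thm}

\subsection{Zariski dense parameters}
Assume the hypotheses of Theorem \ref{theo:simple}, and let $\hh$ be the Lie algebra of $H$. Let $E\subset\La$ be the set where $\Ad\rho_\la$ is reducible over $\cc$. Let $\La^0$ be the set where $\rho_\la(G)$ is Zariski dense in $H$ viewed as a \emph{real} algebraic group.

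\begin{lem}\label{lem:generic}
The set $E$ is a proper analytic subset, and for $\la\notin E$ the group $\rho_\la(G)$ is finite or Zariski dense in the complex group $H$. The set $\La^0$ is open and consists of SIP parameters. Its complement has zero Lebesgue measure. If $r\geq2$, it also has zero $(2m-1)$-dimensional Hausdorff measure.
\end{lem}

\begin{proof}
By Burnside's theorem, $E$ is the set where $\Ad\rho_\la(G)$ fails to span $\mathrm{End}(\hh)$. It is therefore analytic, and it misses the Zariski dense parameters.

Let $\la\notin E$. The Lie algebra of the complex Zariski closure of $\rho_\la(G)$ is an invariant subspace, so it is $0$ or $\hh$. If $\mathfrak l$ is the Lie algebra of the real Zariski closure, then $\mathfrak l\cap i\mathfrak l$ and $\mathfrak l+i\mathfrak l$ are invariant complex subspaces. This leaves three cases. If $\mathfrak l=0$, the group is finite and all the $t_g(\la)$ are algebraic numbers. If $\mathfrak l$ is a real form of $\hh$, all the $t_g(\la)$ are real. If $\mathfrak l=\hh$, then $\la\in\La^0$.

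For $\la\in\La^0$, the representation is strongly irreducible because $H$ is connected, and some $t_g(\la)$ is not real. Furthermore, a Zariski dense subgroup of a real semisimple group contains a loxodromic element, that is, one whose Jordan projection is interior to the Weyl chamber \cite[Chapter 6]{bq}. Such an element is proximal on $V$, since the highest weight space is a line. Thus $\La^0$ is the set of $\la\notin E$ such that some $g_\la$ is proximal and some $t_h(\la)$ is not real. This set is open.

Finally, fix $g$ with $t_g$ non-constant. The complement of $\La^0$ lies in
\[
E\ \cup\ t_g^{-1}(\overline{\mathbb Q})\ \cup\ \bigcap_{h\in G}t_h^{-1}(\re).
\]
The first two sets are countable unions of proper analytic subsets. Outside a proper analytic subset, the third one is contained in a real submanifold of codimension $r$.
\end{proof}

\section{Intersecting the bifurcation current with a positive closed current}\label{sec:current}

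In \S\S\ref{subs:estimate}--\ref{subs:support}, every $\rho_\la$ is assumed to be SIP, and $\mu$ is admissible.

\subsection{A uniform estimate}\label{subs:estimate}
For $\bg=(g_1,g_2,\ldots)\in G^\nn$, $\la\in\La$ and $x\in\pp(V)$, put
\[
Y(\la,x,\bg)=\sup_{n\geq0}\ \log\frac{\norm{(g_n\cdots g_1)_\la}}{\norm{(g_n\cdots g_1)_\la\, x}}\ \geq0 .
\]
Under \eqref{eq:M} alone we cannot expect $Y$ to be integrable. However, it becomes integrable on a set of sequences which depends neither on $\la$ nor on $x$.

In the next lemma we replace $\mu$ by $\left(\frac12(\mu+\delta_e)\right)^q$ for some $q\geq1$. The new measure is admissible, and its Lyapunov exponent is $\frac q2\chi$.

\begin{lem}\label{lem:tail}
Let $\la_0\in\La$. After such a replacement, there exist a compact neighborhood $K$ of $\la_0$, a set $A\subset G^\nn$ of positive measure and a constant $C$ such that
\[
\int_AY(\la,x,\bg)\,d\mu^\nn(\bg)\leq C\qquad\text{for all }\la\in K,\ x\in\pp(V).
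\]
\end{lem}

\begin{proof}
Let $\varphi(\gamma,x)=2\log\norm{\gamma x}-\log\Vert\wedge^2\gamma\Vert$. By Theorem \ref{thm:furstenberg} {\it i.} and {\it ii.}, if $q$ is large then $\int\varphi(g_{\la_0},x)\,d\mu(g)>0$ for all $x$. This integral is continuous in $(\la,x)$. So there exist a compact neighborhood $K$ of $\la_0$ and $c>0$ such that
\[
\int\varphi(g_\la,x)\,d\mu(g)\geq5c\qquad\text{for }\la\in K,\ x\in\pp(V).
\]
Write $L=L_K$, so that $\abs{\varphi(g_\la,x)}\leq4L(g)$. Choose $Q$ with $\int_{\set{L>Q}}4L\,d\mu\leq c$. By the strong law of large numbers, if $b$ is large enough, the set $A$ of sequences satisfying
\begin{equation}\label{eq:A}
2L(g_{n+1})+\sum_{j=1}^n4L(g_j)\mathbf 1_{\set{L(g_j)>Q}}\leq2cn+b\qquad\text{for all }n\geq0
\end{equation}
has positive measure.

Now fix $\la\in K$, which we omit from the notation, and a unit vector $x$. Put $w_n=g_n\cdots g_1$, $R_n=\norm{w_n}/\norm{w_nx}$ and $\Phi_n=\sum_{j=1}^n\varphi(g_j,[w_{j-1}x])$. Submultiplicativity gives $\Vert\wedge^2w_n\Vert/\norm{w_nx}^2\leq e^{-\Phi_n}$. For a unit vector $y$, write $w_ny=t\,w_nx+z$ with $z\perp w_nx$. Then $\abs t\leq R_n$ and $\norm z\leq\Vert\wedge^2w_n\Vert/\norm{w_nx}$. Applying $g_{n+1}$ and using $\norm{w_{n+1}x}\geq e^{-L(g_{n+1})}\norm{w_nx}$, we get
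\begin{equation}\label{eq:R}
R_{n+1}\leq R_n+e^{2L(g_{n+1})-\Phi_n},\qquad R_0=1.
\end{equation}

Let $\Phi_n'$ be the sum obtained from $\Phi_n$ by keeping only the terms with $L(g_j)\leq Q$. Its increments are bounded by $4Q$, and their conditional expectations given the preceding steps are at least $4c$. Take $s\in(0,1]$ with $4Qs\leq1$ and $16Q^2s\leq c$. Since $e^{-t}\leq1-t+t^2$ for $\abs t\leq1$, we obtain $\int e^{-s\Phi'_n}d\mu^\nn\leq e^{-3scn}$. On $A$, inequalities \eqref{eq:A} and \eqref{eq:R} yield
\[
e^{sY}\leq1+\sum_{n\geq0}e^{s(2cn+b-\Phi_n')}.
\]
Therefore $s\int_AY\,d\mu^\nn\leq\int_Ae^{sY}d\mu^\nn\leq1+e^{sb}\sum_{n\geq0}e^{-scn}$, and this bound does not depend on $(\la,x)$.
\end{proof}

\subsection{The case of equality}
The next proposition involves no complex analysis. The function $u$ in its proof comes from a classical construction, used by Loynes \cite{loynes} for stationary queues and familiar from ergodic optimization.

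\begin{prop}\label{prop:equality}
Every $\la_0\in\La$ has a compact neighborhood $K$ with the following property. Let $\sigma$ be a finite signed measure on $K$ such that
\[
D(g):=\int\log\norm{g_\la}\,d\sigma(\la)\geq0\quad\text{for all }g\in G,\qquad\text{and}\qquad\int\chi\,d\sigma=0.
\]
Then $D(h_n)=o(n)$ for every sequence $(h_n)$ in $G$ with $L_K(h_n)=O(n)$.
\end{prop}

\begin{proof}
The statement is unchanged if $\chi$ is multiplied by a positive constant. So we may modify $\mu$ and take $K$, $A$, $C$ as in Lemma \ref{lem:tail}. Write $L=L_K$, and let $\norm\sigma$ be the total mass of $\abs\sigma$.

\medskip

\noindent{\bf Step 1.} A real cocycle whose backward sums are bounded below.

We work on $(G^\zz,\mu^\zz)$, with the shift $\theta:(g_n)\mapsto(g_{n+1})$. A sequence $\bg$ splits into two independent halves $\bg^+=(g_0,g_1,\ldots)$ and $\bg^-=(g_{-1},g_{-2},\ldots)$. Let $\xi_\la(\bg)$ be the line associated with $\bg^+$ by Theorem \ref{thm:furstenberg} {\it iv}. It is a Borel function of $(\la,\bg)$, because the orthogonal projection onto it is the limit of $\gamma_n\gamma_n^*/\norm{\gamma_n}^2$, where $\gamma_n=(g_0\cdots g_n)_\la$. It satisfies $\xi_\la(\bg)=(g_0)_\la\,\xi_\la(\theta\bg)$. By Fubini's theorem, for a.e. $\bg$ all the $\xi_\la(\theta^n\bg)$ are defined for $\abs\sigma$-a.e. $\la$. Set
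\[
f(\bg)=\int\log\norm{(g_0)_\la\,\xi_\la(\theta\bg)}\,d\sigma(\la),\qquad
\Delta(\bg)=\int Y(\la,\xi_\la(\bg),\bg^-)\,d\abs\sigma(\la).
\]
Then $\abs f\leq\norm\sigma L(g_0)$ is integrable, and $\int f\,d\mu^\zz=\int\chi\,d\sigma=0$ by Theorem \ref{thm:furstenberg} {\it iii}. Since $\xi_\la$ depends only on $\bg^+$, Lemma \ref{lem:tail} gives
\begin{equation}\label{eq:Delta}
\int_A\Delta(\bg^-,\bg^+)\,d\mu^\nn(\bg^-)\leq C\norm\sigma\qquad\text{for a.e. }\bg^+.
\end{equation}
By the equivariance of $\xi_\la$ and the positivity of $D$, for every $n\geq0$,
\[
\sum_{j=1}^nf(\theta^{-j}\bg)=\int\log\norm{(g_{-n}\cdots g_{-1})_\la\,\xi_\la(\bg)}\,d\sigma\geq D(g_{-n}\cdots g_{-1})-\Delta(\bg)\geq-\Delta(\bg).
\]

\medskip

\noindent{\bf Step 2.} The forward sums are bounded above by a constant.

Put $u=\sup_{n\geq0}\big(-\sum_{j=1}^nf\circ\theta^{-j}\big)$. Then $0\leq u\leq\Delta$ and $u\circ\theta=\max(0,u-f)$. The set $\set{u<\infty}$ is invariant, and it has positive measure by \eqref{eq:Delta}. By ergodicity $u$ is finite a.e., and we can write
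\[
f+u\circ\theta-u=\max(f-u,0).
\]
The right hand side lies between $0$ and $\abs f$, so $u\circ\theta-u$ is integrable. Its integral is zero, as one sees by replacing $u$ with $\min(u,N)$ and letting $N\to\infty$ under dominated convergence. Since $\int f\,d\mu^\zz=0$, the right hand side vanishes a.e. Thus $f=u-u\circ\theta$, and almost surely
\[
\int\log\norm{(g_0\cdots g_{n-1})_\la\,\xi_\la(\theta^n\bg)}\,d\sigma=\sum_{j=0}^{n-1}f(\theta^j\bg)\leq u(\bg)\leq\Delta(\bg).
\]
The left hand side depends only on $\bg^+$. Integrating over $\bg^-\in A$, we find that it is almost surely at most $C':=C\norm\sigma/\mu^\nn(A)$.

\medskip

\noindent{\bf Step 3.} Conclusion.

Any $h\in G$ is a product of elements of $\supp(\mu)$, say $n$ of them. Condition on the event, of positive probability, that $g_0,\ldots,g_{n-1}$ are these elements. The law of $\xi_\la(\theta^n\bg)$ is still $\nu_\la$, so Step 2 gives $\iint\log\norm{h_\la x}d\nu_\la(x)\,d\sigma(\la)\leq C'$. Hence
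\[
0\leq D(h)\leq C'+\int e_\la(h)\,d\abs\sigma(\la),\qquad\text{where }\ e_\la(h)=\int\log\frac{\norm{h_\la}}{\norm{h_\la x}}\,d\nu_\la(x).
\]
The integrand defining $e_\la(h)$ lies in $[0,2L(h)]$. By the singular value decomposition, there is a unit vector $v$ such that $\norm{h_\la x}\geq\norm{h_\la}\abs{\langle x,v\rangle}$ for all unit vectors $x$. So for $0<\delta<1$,
\[
e_\la(h)\leq\log(1/\delta)+2L(h)\sup_{\norm v=1}\nu_\la\set{x,\ \abs{\langle x,v\rangle}\leq\delta}.
\]
For fixed $\la$ the supremum tends to $0$ with $\delta$, by compactness and because $\nu_\la$ gives no mass to hyperplanes. Therefore $\frac1ne_\la(h_n)\to0$ for every $\la\in K$. These functions are uniformly bounded, and dominated convergence finishes the proof.
\end{proof}

\subsection{The support of $T_\mu\wedge S$}\label{subs:support}
Call \emph{growth function} a continuous psh function on $\La$ which is the pointwise limit of $\frac1n\log\norm{(h_n)_\la}$, where $h_n$ is a product of $O(n)$ elements of a fixed finite subset of $G$. Each $\ell_g$ is a growth function, so the following statement contains Theorem \ref{theo:current}.

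\begin{thm}\label{thm:current}
Let $S$ be a positive closed current of bidegree $(p,p)$ with $0\leq p<m$, and let $U\subset\La$ be open. The following assertions are equivalent:
\begin{enumerate}[i.]
\item $T_\mu\wedge S=0$ on $U$;
\item $dd^c\psi\wedge S=0$ on $U$ for every growth function $\psi$;
\item $dd^c\ell_g\wedge S=0$ on $U$ for every $g\in G$.
\end{enumerate}
\end{thm}

\begin{proof}
The assertions are local. So we may assume that $U$ lies in a chart, with standard K\"ahler form $\omega$, and in a set $K$ given by Proposition \ref{prop:equality}. For a test function $\phi\geq0$ in $U$, consider the signed measure $\sigma_\phi=dd^c\phi\wedge S\wedge\omega^{m-p-1}$. For every continuous psh function $v$,
\[
\int v\,d\sigma_\phi=\int\phi\;dd^cv\wedge S\wedge\omega^{m-p-1}\geq0.
\]
A positive current vanishes if its trace measure does. Hence $dd^cv\wedge S=0$ on $U$ if and only if $\int v\,d\sigma_\phi=0$ for all such $\phi$.

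Assume {\it i.} Each $\sigma_\phi$ then satisfies the hypotheses of Proposition \ref{prop:equality}. By dominated convergence, $\int\psi\,d\sigma_\phi=\lim\frac1nD(h_n)=0$, which is {\it ii}. Clearly {\it ii.} implies {\it iii}. Finally, assume {\it iii.} By Theorem \ref{thm:as}, the uniformly bounded functions $\frac1n\int\ell_g\,d\mu^n(g)$ converge pointwise to $\chi$ on $K$. Therefore $\int\chi\,d\sigma_\phi=0$.
\end{proof}

\subsection{The support of $T_\mu$}
We can now treat the case $k=1$.

\begin{prop}\label{prop:k1}
Assume either that all the $\rho_\la$ are SIP, or that the family is as in Theorem \ref{theo:simple}. Let $\mu$ be admissible and let $U$ be a connected open set. The following assertions are equivalent:
\begin{enumerate}[i.]
\item the family is proximally stable on $U$;
\item $\chi$ is pluriharmonic on $U$;
\item every $\ell_g$ is pluriharmonic on $U$.
\end{enumerate}
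In particular, $\supp(T_\mu)=\Bif$.
\end{prop}

\begin{proof}
In both cases almost every parameter is SIP, by Lemma \ref{lem:generic}.

Assume {\it i.}, and let $P\subset G$ be the set of elements that are proximal over $U$. For $g\in P$ the dominant eigenvalue is holomorphic. So the functions $u_n=\frac1n\int_P\ell_g\,d\mu^n(g)$ are pluriharmonic on $U$, and they are locally uniformly bounded. Let $\la\in U$ be SIP. Since $\chi^\wedge(\la)<2\chi(\la)$, Theorem \ref{thm:as} applied to $\rho_\la$ and $\wedge^2\rho_\la$ shows that $\mu^n(P)\to1$, and then that $u_n(\la)\to\chi(\la)$. This gives {\it ii}.

Assume {\it ii.} If all the parameters are SIP, {\it iii.} is Theorem \ref{thm:current} with $S=1$. In the other case, the function $\chi^\wedge-2\chi$ is psh and non-positive on $U$, and it is negative at SIP parameters. By the maximum principle it is negative throughout $U$. Let $\la\in U\setminus E$. As $\chi(\la)>0$, the group $\rho_\la(G)$ is infinite, hence Zariski dense, hence strongly irreducible. As $\chi^\wedge(\la)<2\chi(\la)$, the normalized random products accumulate on matrices of rank one, so $\rho_\la$ is SIP. By Theorem \ref{thm:current}, every $\ell_g$ is pluriharmonic on $U\setminus E$. Being continuous, it is pluriharmonic on $U$.

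Assume {\it iii.} For each $g$, the function $\ell_g^\wedge-2\ell_g$ is psh and non-positive on $U$. It is thus everywhere negative or identically zero, which is {\it i}.
\end{proof}

\section{The supports of the exterior powers}\label{sec:powers}

In \S\S\ref{subs:tangency}--\ref{subs:induction}, the family is as in Theorem \ref{theo:simple}.

\subsection{Persistent tangencies}\label{subs:tangency}
Say that $a\in G$ is \emph{split} over a subset of $\La$ if, near this subset, $a_\la$ is proximal and diagonalizable, and its distinct eigenvalues $\alpha_1,\alpha_2,\ldots$ and spectral projectors $\pi_1,\pi_2,\ldots$ are holomorphic in $\la$, with the $\alpha_i$ remaining pairwise distinct. We let $\alpha_1$ be the dominant eigenvalue, so $\pi_1$ has rank one. For a second split element $b$ we use the notation $\beta_j$, $\pi'_j$.

For $y\in G$, the equation $\pi_1y_\la\pi_1'=0$ means that $y_\la$ maps the attracting point of $b_\la$ into the repelling hyperplane of $a_\la$. If this persists in a stable family, it forces a relation between the eigenvalues of $a$ and $b$. This is analogous to Palis's modulus for heteroclinic tangencies \cite{palis}.

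\begin{lem}\label{lem:tangency}
Let $Z\subset\La^0$ be a connected complex submanifold over which $a$ and $b$ are split, and suppose that $\pi_1y_\la\pi_1'=0$ on $Z$. If the restricted family is proximally stable on $Z$, there exist $s>0$ and indices $i\neq i'$, $j\neq j'$ such that
\[
s\,d\log(\alpha_i/\alpha_{i'})+d\log(\beta_j/\beta_{j'})=0\quad\text{along }Z.
\]
\end{lem}

\begin{proof}
Let $\mathcal E$ be the set of pairs $(i,j)$ such that $\pi_iy_\la\pi'_j\not\equiv0$ on $Z$. By analytic continuation we may shrink $Z$, so we assume that these matrices vanish nowhere. For $s>0$,
\[
\psi_s(\la):=\lim_{n\to\infty}\frac1n\log\big\Vert(a^{\lfloor sn\rfloor}yb^n)_\la\big\Vert=\max_{(i,j)\in\mathcal E}\big(s\log\abs{\alpha_i}+\log\abs{\beta_j}\big)
\]
is a growth function on $Z$. Take any admissible measure, for instance a finitely supported one. Proposition \ref{prop:k1} and Theorem \ref{thm:current}, applied to the family over $Z$, show that $\psi_s$ is pluriharmonic.

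Since $y_\la$ is invertible, $\mathcal E$ contains a pair $(i,1)$ and a pair $(1,j)$. It does not contain $(1,1)$. Fix $\la_1\in Z$. For small $s$, the maximum defining $\psi_s(\la_1)$ is attained only at pairs with $j=1$, hence with $i\neq1$. For large $s$ it is attained only at pairs with $i=1$. So the convex piecewise affine function $s\mapsto\psi_s(\la_1)$ has a corner at some $s>0$. There the maximum is attained at two pairs $(i,j)$ and $(i',j')$ with $\abs{\alpha_i(\la_1)}\neq\abs{\alpha_{i'}(\la_1)}$, and necessarily $j\neq j'$.

The two corresponding pluriharmonic functions are at most $\psi_s$, with equality at $\la_1$. By the maximum principle both equal $\psi_s$. Thus $s\log\abs{\alpha_i/\alpha_{i'}}+\log\abs{\beta_j/\beta_{j'}}=0$ on $Z$, and we conclude by applying $\partial$.
\end{proof}

\subsection{Elements with unrelated eigenvalues}
To rule out the relation of Lemma \ref{lem:tangency}, we look at the first jet of the family as a representation into $\hh\rtimes H$. This point of view is developed much further by Sambarino \cite{sambarino}. We only need the following.

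\begin{lem}\label{lem:jet}
Let $\la_0\in\La^0$, and let $\tau$ be a tangent vector at $\la_0$ such that $dt_h(\tau)\neq0$ for some $h\in G$. For every finite set $\mathcal C\subset\cc^*$ there exists $a\in G$, split near $\la_0$, such that
\[
d\log(\alpha_i/\alpha_{i'})(\tau)\notin c\,\re\qquad\text{for all }c\in\mathcal C\text{ and }i\neq i'.
\]
\end{lem}

\begin{proof}
In this proof we use the real Zariski topology. The formula
\[
\widetilde\rho(g)=\big((\partial_\tau g_\la)\,g_{\la_0}^{-1},\ g_{\la_0}\big)
\]
defines a homomorphism $G\to\hh\rtimes H$. The closure $\widetilde H$ of its image projects onto $H$. The intersection $\widetilde H\cap\hh$ is an $H$-invariant real subspace. As $\hh$ is also simple as a real Lie algebra, this subspace is $0$ or $\hh$. If it were $0$, then $\widetilde H$ would be the graph of a smooth cocycle $H\to\hh$, which is a coboundary by Whitehead's lemma. There would then exist $X_0\in\hh$ with $\partial_\tau g_\la=X_0g_{\la_0}-g_{\la_0}X_0$ for all $g$, and every $dt_h(\tau)$ would vanish. Hence $\widetilde H=\hh\rtimes H$, which is irreducible.

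Let $P\subset G$ be the set of elements that are proximal at $\la_0$. We claim that $\widetilde\rho(P)$ is still dense. Fix $a_0\in P$, with dominant spectral projector $\pi$. If $\tr(\pi h_{\la_0})\neq0$, then $a_0^nh\in P$ for all $n$ larger than some $n_0$. The closure of the semigroup $\set{\widetilde\rho(a_0)^n,\ n>n_0}$ is a group, so the closure of $\widetilde\rho(P)$ contains $\widetilde\rho(h)$. Since the condition $\tr(\pi\gamma)\neq0$ defines a non-empty open subset of $H$, the claim follows.

Let $H'\subset H$ be the non-empty open set of elements having as many distinct eigenvalues on $V$ as $V$ has weights. Every root is a difference of two weights, so the elements of $H'$ are regular semisimple. On $H'$ the eigenvalues and spectral projectors are locally holomorphic. The ratio of two distinct eigenvalues has non-zero differential at each $\gamma\in H'$, because on the maximal torus containing $\gamma$ it is a non-trivial character.

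Consider the set $\mathcal N$ of pairs $(X,\gamma)$ such that either $\gamma\notin H'$, or the logarithmic derivative of one of these ratios in the direction $X\gamma$ belongs to $\bigcup_{c\in\mathcal C}c\,\re$. It is semi-algebraic, and its fibers over $H'$ are finite unions of real hyperplanes. So it has smaller dimension than $\hh\rtimes H$ and is not dense. Any $a\in P$ with $\widetilde\rho(a)\notin\mathcal N$ has the required properties.
\end{proof}

\subsection{Hypersurfaces along which the family bifurcates}

\begin{prop}\label{prop:hypersurface}
Assume that $r\geq2$, and let $U$ be an open set meeting $\Bif$. There exist a ball $B\subset U\cap\La^0$, elements $a,b,y\in G$ with $a$ and $b$ split over $B$, and a connected, locally closed, smooth hypersurface $Z\subset B$ such that:
\begin{enumerate}[i.]
\item $\pi_1y_\la\pi_1'$ vanishes on $Z$, but not identically on $B$;
\item the family restricted to $Z$ has rank at least $r-1$ and is not proximally stable.
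\end{enumerate}
\end{prop}

\begin{proof}
{\bf Step 1.} A generic point at which eigenvalues cross.

By Proposition \ref{prop:k1}, there exists $g\in G$ such that $R:=dd^c\ell_g$ is non-zero on $U$. This current gives no mass to proper analytic subsets. So we may shrink $U$ to a ball on which $R\neq0$, and on which the distinct eigenvalues $\gamma_j$ of $g_\la$ and its spectral projectors $\Pi_j$ are holomorphic. Then $\ell_g=\max_j\log\abs{\gamma_j}$ is locally Lipschitz, and the mass of $R$ in balls of radius $\varepsilon$ is locally $O(\varepsilon^{2m-1})$. Consequently $R$ gives no mass to sets of zero $(2m-1)$-dimensional Hausdorff measure. We call such sets negligible.

Group the indices into classes, $j$ and $j'$ being in the same class when $\abs{\gamma_j}\equiv\abs{\gamma_{j'}}$. Within a class, the ratios of eigenvalues are constants of modulus $1$. Choose one eigenvalue $\gamma_I$ in each class $I$, and put
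\[
\Sigma_{IJ}=\set{\abs{\gamma_I}=\abs{\gamma_J}}\quad(I\neq J),\qquad\Sigma=\bigcup_{I\neq J}\Sigma_{IJ}.
\]
The closed set $\Sigma$ is nowhere dense and contains $\supp(R)\cap U$. Let $N_j=(\gamma_j^{-1}g_\la-\mathrm{id})\Pi_j$, with the convention $N_j^0=\Pi_j$. Let $l_I\geq0$ be the largest integer $l$ such that $N_j^l\not\equiv0$ for some $j\in I$, and set $M_I=\sum_{j\in I}N_j^{l_I}$. This matrix is not identically zero.

Choose $\la_0\in\supp(R)\cap U$ such that:
\begin{enumerate}[(a)]
\item $\la_0\in\La^0$, and the $dt_h$ span a space of dimension $r$ at $\la_0$;
\item $M_I(\la_0)\neq0$ for every $I$;
\item for all the pairs with $\la_0\in\Sigma_{IJ}$, the forms $d(\gamma_I/\gamma_J)$ are non-zero at $\la_0$ and have the same kernel $W$.
\end{enumerate}
This is possible because each condition fails only on a negligible set. For (a) this follows from Lemma \ref{lem:generic}, as $r\geq2$. For (c), note that $\gamma_I/\gamma_J$ is non-constant when $\Sigma_{IJ}\neq\emptyset$. Also, the points of $\Sigma_{IJ}\cap\Sigma_{I'J'}$ at which the two differentials are independent form a submanifold of real codimension $2$.

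\medskip

\noindent{\bf Step 2.} The choice of $a$ and $b$.

Since $W$ is a hyperplane and $r\geq2$, there exists $\tau\in W$ with $dt_h(\tau)\neq0$ for some $h$. Apply Lemma \ref{lem:jet} with $\mathcal C=\set1$ to get an element $b$. Then apply it with $\mathcal C=\set{d\log(\beta_j/\beta_{j'})(\tau),\ j\neq j'}$ to get an element $a$. Let $B\Subset U\cap\La^0$ be a small ball around $\la_0$ over which $a$ and $b$ are split, and on which the $dt_h$ everywhere span a space of dimension $r$. By construction, each of the holomorphic functions on $B$
\begin{equation}\label{eq:Theta}
\Theta=\kappa\log(\alpha_i/\alpha_{i'})+(1-\kappa)\log(\beta_j/\beta_{j'}),\qquad\kappa\in[0,1],\ i\neq i',\ j\neq j',
\end{equation}
satisfies $d\Theta(\tau)\neq0$.

\medskip

\noindent{\bf Step 3.} Tangencies accumulate at $\la_0$, and only on $\Sigma$.

This is an instance of the classical behavior of zeros of exponential sums (see \cite{sokal}). Write $\pi_1=v\otimes f$ and $\pi_1'=v'\otimes f'$, where the vectors $v,v'$ and the linear forms $f,f'$ are holomorphic on $B$. By (b) and irreducibility, for each $I$ the polynomial $(\gamma,\gamma')\mapsto f(\gamma M_I\gamma'v')$, taken at $\la_0$, is not identically zero on $H\times H$. By Zariski density there exist $h,h'\in G$ such that all the functions $c_I=f(h_\la M_Ih'_\la v')$ are non-zero at $\la_0$. Shrinking $B$, we assume that they do not vanish on $B$.

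Put $y_n=hg^nh'$ and $F_n=f((y_n)_\la v')$, so that $F_n=0$ is the equation $\pi_1(y_n)_\la\pi_1'=0$. Restrict $n$ to a sequence tending to infinity along which $(\gamma_j/\gamma_I)^n\to1$ for all $I$ and all $j\in I$. From $g_\la^n=\sum_j\gamma_j^n\sum_l\binom nlN_j^l$ we obtain, uniformly on $B$,
\[
F_n=\sum_I\gamma_I^n\binom n{l_I}\big(c_I+o(1)\big).
\]
Near each point of $B\setminus\Sigma$ a single term dominates. Hence on every compact subset of $B\setminus\Sigma$, the function $F_n$ has no zero for large $n$, and $\frac1n\log\abs{F_n}\to\ell_g$.

The functions $\frac1n\log\abs{F_n}$ are uniformly bounded above on $B$. If infinitely many $F_n$ had no zero in some fixed ball around $\la_0$, Harnack's theorem would make $\ell_g$ pluriharmonic in this ball. This is impossible since $\la_0\in\supp(R)$. So there are regular points $\la_n$ of the hypersurfaces $\set{F_n=0}$ with $\la_n\to\la_0$. Let $Z_n$ be a connected neighborhood of $\la_n$ in the regular part of $\set{F_n=0}$.

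\medskip

\noindent{\bf Step 4.} For large $n$, the family is not proximally stable on $Z_n$.

Suppose that it is stable for infinitely many $n$. By Lemma \ref{lem:tangency}, some function $\Theta_n$ of the form \eqref{eq:Theta} is then constant on $Z_n$. Passing to a subsequence, $\Theta_n$ converges locally uniformly to a function $\Theta$ of the same form.

Take coordinates $(z_1,z')$ centered at $\la_0$, with $\tau=\partial/\partial z_1$. Since $d\Theta(\tau)\neq0$, there is a polydisk around $\la_0$ in which, for large $n$, the level set $\set{\Theta_n=\Theta_n(\la_n)}$ is a graph $\Gamma_n$ over the $z'$ variables. These graphs converge to the graph $\Gamma=\set{\Theta=\Theta(\la_0)}$. As $\Gamma_n$ contains an open piece of $Z_n$, the function $F_n$ vanishes on all of $\Gamma_n$. By Step 3, $\Gamma\subset\Sigma$.

The real analytic function $\prod_{I\neq J}\log\abs{\gamma_I/\gamma_J}$ thus vanishes on the connected manifold $\Gamma$, and so does one of its factors. The corresponding ratio $\gamma_I/\gamma_J$ is constant on $\Gamma$, and (c) gives $T_{\la_0}\Gamma=W$. This is a contradiction, because $\tau\in W$ and $d\Theta(\tau)\neq0$.

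It remains to take $y=y_n$ and $Z=Z_n$ for a large $n$. Restricting the $dt_h$ to a hyperplane lowers the dimension of their span by at most one, so the rank on $Z$ is at least $r-1$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:simple}}\label{subs:induction}
Write $\chi_i$ and $T_i$ for the exponent and the current of $\mu_i$. Proposition \ref{prop:k1} gives $\supp(T_1\wedge\cdots\wedge T_k)\subset\supp(T_1)=\Bif$, with equality when $k=1$. We prove equality for $k\leq r$ by induction on $k$, for all families at once.

Let $2\leq k\leq r$, let $U$ be an open set meeting $\Bif$, and take $B$, $a$, $b$, $y$, $Z$ as in Proposition \ref{prop:hypersurface}. Put $S=T_2\wedge\cdots\wedge T_k$. The family restricted to $Z$ satisfies the hypotheses of the theorem, with rank at least $k-1$. Its bifurcation locus is not empty, since $Z$ is connected. By the induction hypothesis,
\[
dd^c(\chi_2|_Z)\wedge\cdots\wedge dd^c(\chi_k|_Z)\neq0.
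\]
In other words, $[Z]\wedge S\neq0$ in an open set $B'\subset B$ in which $Z$ is closed.

Suppose that $T_1\wedge S=0$ on $B$. By Theorem \ref{thm:current}, $dd^c\ell_w\wedge S=0$ on $B$ for every $w\in G$. By Burnside's theorem we can choose $h\in G$ such that $F=\tr(\pi_1y_\la\pi_1'h_\la)$ is not identically zero on $B$. This function vanishes on $Z$. Let $w_n=a^nyb^nh$. Locally uniformly on $B$,
\[
(\alpha_1\beta_1)^{-n}(w_n)_\la\longrightarrow\pi_1y_\la\pi_1'h_\la .
\]
The limit has rank at most one, so its spectral radius is $\abs F$. The psh functions $\ell_{w_n}-n\log\abs{\alpha_1\beta_1}$ are therefore locally uniformly bounded above and converge pointwise to $\log\abs F$. They converge in $L^1_{\rm loc}$ as well, so $dd^c\ell_{w_n}\to dd^c\log\abs F$.

Since $\chi_2,\ldots,\chi_k$ are continuous on $B\subset\La^0$, we may pass to the limit in $dd^c\ell_{w_n}\wedge S=0$. We get $dd^c\log\abs F\wedge S=0$. But by the Poincar\'e--Lelong formula, $dd^c\log\abs F$ dominates a positive multiple of $[Z]$ in $B'$. This contradiction shows that $T_1\wedge S\neq0$ on $U$, and completes the induction.

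\medskip

Now let $k>r$. Outside a proper analytic subset, there are local coordinates $(z',z'')\in\cc^r\times\cc^{m-r}$ in which all the $t_g$ depend only on $z'$. When $z'$ is fixed, the traces of the powers of $\Ad(g_\la)$ are constant, hence so are its eigenvalues. The roots generate a subgroup of finite index in the character group of a maximal torus. It follows that the eigenvalues of $g_\la$ on $V$ stay in a finite set, so $\ell_g$ depends only on $z'$. By Theorem \ref{thm:as}, so does each $\chi_i$. Thus $T_1\wedge\cdots\wedge T_k$ vanishes outside a proper analytic subset, hence everywhere. \qed

\subsection{M\"obius groups: proof of Theorem \ref{theo:kleinian}}\label{subs:mobius}
Let $H$ be the image of $\PSL$ in its adjoint representation. For the Hilbert--Schmidt structure on $\mathfrak{sl}_2(\cc)$ we have $\norm{\Ad\gamma}=\norm\gamma^2$, so passing to $H$ multiplies the Lyapunov exponents by $2$. Moreover $\tr\Ad\gamma=\tr^2\gamma-1$, non-elementary subgroups are Zariski dense, and $\Ad\gamma$ is proximal if and only if $\gamma$ is loxodromic. So Theorem \ref{theo:simple} applies, and we only have to check that the two notions of stability agree. A quasi-conformal conjugacy preserves loxodromic elements, which gives one implication.

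For the other we use the theorem of Sullivan \cite{sullivan} and Bers \cite{bers}, in the form given in \cite[\S2.2]{dd}: in a holomorphic family of faithful non-elementary representations of a finitely generated group, not all conjugate in $\PSL$, any two members are quasi-conformally conjugate.

Let $U$ be a ball on which the family is proximally stable. If $\tr^2(g_\la)\in[0,4]$ at one point of $U$, this holds on all of $U$, and $\tr^2(g_\la)$ is constant by the open mapping theorem. Two M\"obius transformations share a fixed point exactly when their commutator has trace $2$ \cite[Theorem 4.3.5]{beardon}. So for $g,h\in G$, the property that $g_\la$ and $h_\la$ share a fixed point does not depend on $\la\in U$.

By Lemma \ref{lem:generic}, $U$ contains a non-elementary parameter. Choose $h_1,h_2,h_3\in G$ which at this parameter are loxodromic with pairwise disjoint sets of fixed points. They remain so throughout $U$, hence every $\rho_\la$, $\la\in U$, is non-elementary. Furthermore, $g_\la=\mathrm{id}$ if and only if $g_\la$ shares a fixed point with each $(h_i)_\la$. Therefore the kernel $N$ of $\rho_\la$ is constant on $U$. The induced representations of $G/N$ are faithful, and they are not all conjugate since $r\geq1$. The theorem of Sullivan and Bers shows that every parameter of $U$ is stable. \qed

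\section{Further comments}\label{sec:further}

\subsection{Semisimple groups}\label{subs:semisimple}
Let $G$ be the free group on two generators. Take two families $(\rho'_z)$ and $(\rho''_w)$ of non-elementary representations into $\SL(2,\cc)$, each of rank $1$ and parameterized by a disk. Choose the first to consist of Schottky representations, and the second to have a non-empty bifurcation locus. The family $\rho'_z\otimes\rho''_w$ has rank $2$ and is generically Zariski dense in $\mathrm{SO}(4,\cc)$. Its Lyapunov exponent is $\chi'(z)+\chi''(w)$, where $\chi'$ is harmonic and $\chi''$ is not. Thus $T_\mu\neq0$ but $T_\mu^2=0$, and Theorem \ref{theo:simple} fails for this group.

Part of the conclusion survives for every family of SIP representations. Applying Theorem \ref{theo:current} to one factor at a time gives
\[
\supp(T_{\mu_1}\wedge\cdots\wedge T_{\mu_k})=\overline{\bigcup_{g_1,\ldots,g_k\in G}\supp\left(dd^c\ell_{g_1}\wedge\cdots\wedge dd^c\ell_{g_k}\right)}.
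\]
In particular this set never depends on the admissible measures $\mu_i$.

\subsection{Open questions}
Our results concern supports only. They do not decide whether the currents attached to different random walks are mutually singular, a question raised in \cite[\S5.2.1]{dd}. It would also be interesting to have a quantitative form of Proposition \ref{prop:equality}, giving lower bounds on the mass of $T_\mu^r$ in small balls centered on $\Bif$.

\end{document}
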